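\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb CP}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\mas}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Toric fibres in closed symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

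\begin{abstract}
We classify the toric fibres of every closed toric symplectic four-manifold up to Hamiltonian isotopy, and we determine all maps that such isotopies induce on relative homology. For non-monotone $S^2\times S^2$, the classification is the billiard theorem of Brendel--Kim. The general case involves a new obstruction, which comes from small exceptional spheres. As applications we (1) disprove Brendel's symmetric probe conjecture in every dimension $2n\geqslant4$, (2) classify the toric fibres of the one-fold blow-up of $\CP^2$, and (3) compute the Hamiltonian monodromy groups of split tori that Brendel--Kim left open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $(X,\omega)$ be a closed toric symplectic four-manifold with moment map $\mu$ and moment polygon
\[
\Delta=\{\ell_1\geqslant0,\dots,\ell_N\geqslant0\}\subset\R^2 .
\]
Here $\ell_i$ is the integral affine distance to the $i$-th edge, and $\xi_i=d\ell_i\in\Z^2$ is the primitive inward normal. Edges are ordered counterclockwise, and all lengths are integral affine lengths. For $x\in\Int\Delta$, the \emph{toric fibre} $T(x)=\mu^{-1}(x)$ is a Lagrangian torus. We write $T(x)\cong T(y)$ if a Hamiltonian diffeomorphism maps one fibre to the other.

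This relation is known for $\CP^2$ by Shelukhin--Tonkonog--Vianna \cite{STV}, for monotone $S^2\times S^2$ by Brendel \cite{Bre}, and for split tori in non-monotone $S^2\times S^2$ by Brendel--Kim \cite{BK}. The last paper notes that it is unknown already for the one-fold blow-up of $\CP^2$. We determine it for every $X$.

Set
\[
d(x)=\min_i\ell_i(x),\qquad \#_d(x)=\#\{i\mid\ell_i(x)=d(x)\},\qquad M=\max d,\qquad \Delta_h=\{d\geqslant h\}.
\]
For $h<M$ the set $\Delta_h$ is a Delzant polygon, and $\Delta_M$ is a point or a segment. For $h<M$, let $G_h\subset\R$ be the group generated by the edge lengths of $\Delta_h$. For $x\in\partial\Delta_h$, let $s(x)\in\R/G_h$ be the length of a counterclockwise arc of $\partial\Delta_h$ from any vertex to $x$.

\begin{theorem}\label{thm:main}
Let $x\neq y$ be points of $\Int\Delta$ and let $h=d(x)$. Then $T(x)\cong T(y)$ if and only if $d(y)=h$ and one of the following holds:
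\begin{enumerate}
\item $h<M$, $\#_d(x)=\#_d(y)=1$ and $s(x)=\pm s(y)$ in $\R/G_h$;
\item $h<M$ and $\#_d(x)=\#_d(y)=2$;
\item $h=M$, the set $\Delta_M$ is a segment with $\#_d=3$ at both endpoints, and $x,y$ are symmetric about its midpoint.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\Delta=[-1-\alpha,1+\alpha]\times[-\alpha,\alpha]$ and $r=\alpha-h$. Then $\Delta_h$ is the billiard table $\square_r$ of \cite{BK}, and $G_h=2\Z+2r\Z$. Theorem~\ref{thm:main} becomes \cite[Theorem 1.3]{BK}, in its unfolded form.
\end{remark}

\subsection{Hamiltonian monodromy}

Theorem~\ref{thm:main} follows from a finer statement. Let $C_i\subset X$ be the sphere over the $i$-th edge. The group $H_2(X,T(x))=\Z^N$ has a basis of disks $D_1,\dots,D_N$ of Maslov index two with
\[
\partial D_i=\xi_i,\qquad \omega(D_i)=\ell_i(x),\qquad C_i\cdot D_j=\delta_{ij},
\]
and $H_2(X)=\ker\partial$. Let $\cD(x)=\{D_i\mid\ell_i(x)=d(x)\}$.

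An edge of a Delzant polygon is a \emph{$k$-edge} if its sphere has self-intersection $k$. We say that the $i$-th edge is \emph{contracted at time $\eps_i\leqslant M$} if, as $t$ increases to $\eps_i$, it is eventually a $(-1)$-edge of $\Delta_t$ whose length tends to zero. For all other edges we set $\eps_i=\infty$.

\begin{definition}
An isomorphism $\Phi\colon H_2(X,T(x))\to H_2(X,T(y))$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] it is the identity on $H_2(X)$;
\item[(A2)] it preserves area and Maslov index;
\item[(A3)] it maps $\cD(x)$ onto $\cD(y)$, so that $d(x)=d(y)$;
\item[(A4)] $C_i\cdot\Phi(a)=C_i\cdot a$ for all $a$ and all $i$ with $\eps_i\leqslant d(x)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main2}
An isomorphism $\Phi\colon H_2(X,T(x))\to H_2(X,T(y))$ is induced by a Hamiltonian diffeomorphism mapping $T(x)$ to $T(y)$ if and only if it is admissible.
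\end{theorem}

Proposition~\ref{prop:list} lists the admissible maps. For $x=y$ this gives the \emph{Hamiltonian monodromy group} $\mathcal H_{T(x)}$, which consists of the automorphisms of $H_1(T(x))$ induced by Hamiltonian diffeomorphisms preserving $T(x)$. The following special case answers \cite[Question 7.2]{BK}: both inclusions in \cite[Theorem 3.5]{BK} are equalities.

\begin{corollary}\label{cor:BK}
Let $\Delta=[-1-\alpha,1+\alpha]\times[-\alpha,\alpha]$, and let $x\in\Int\Delta$ satisfy $x_2>\max\{0,|x_1|-1\}$. In the standard basis,
\[
\mathcal H_{T(x)}=\left\{\begin{pmatrix}\sigma&0\\2k_2&1\end{pmatrix}\;\middle|\;\sigma=\pm1,\ k_2\in\Z,\ (1-\sigma)x_1\in2\Z+2k_2x_2\right\}.
\]
\end{corollary}

\subsection{Application: Symmetric probes}

A \emph{symmetric probe} is a rational segment in a moment polytope whose ends meet the interiors of two facets integrally transversely. Points that are symmetric about its midpoint have Hamiltonian isotopic fibres. Brendel \cite[Conjecture 1.3]{Bre} conjectured that sequences of symmetric probes produce all equivalences of toric fibres, and \cite{BK} confirms this for rectangles.

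\begin{corollary}\label{cor:probes}
For every $n\geqslant2$, the conjecture fails for some closed toric manifold of dimension $2n$. For $n=2$, let $\Delta=\{|x_1|\leqslant1,\ |x_2|\leqslant1,\ |x_1|+x_2\leqslant\frac32\}$. Then $T(\frac15,0)\cong T(0,\frac15)$, but no sequence of symmetric probes relates these fibres.
\end{corollary}

\subsection{Application: The one-fold blow-up}

Let $\Delta=\{x_1,x_2\geqslant0,\ \eps\leqslant x_1+x_2\leqslant1\}$ with $0<\eps<1$. Then $M=\min\{\frac13,\frac{1-\eps}2\}$, and for $h<M$,
\[
G_h=\begin{cases}(1-3h)\Z+(\eps-h)\Z&\text{if }h<\eps,\\ (1-3h)\Z&\text{if }h\geqslant\eps.\end{cases}
\]
So Theorem~\ref{thm:main} answers \cite[Question 7.1]{BK}. For almost every $h<\min\{\eps,M\}$, the equivalence classes of non-vertex points are dense in $\partial\Delta_h$. For $h\geqslant\eps$ they have at most six elements. This transition is caused by (A4), since (A1)--(A3) alone would allow the larger group on all levels.

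\subsection{Methods of proof}

The necessity of (A1)--(A3) is due to Brendel \cite[Theorem 4.7]{Bre} and rests on work of Chekanov \cite{Che}. Condition (A4) is new. Exceptional spheres can be moved off a Lagrangian torus by neck-stretching, see \cite{Wel,DGI}. We use a one-parameter version of that argument to show that small ones can be moved off a toric fibre in only one way.

The constructions take place in almost toric fibrations for which the level sets of $d$ are straight. These fibrations are due to Schmitz \cite{Sch25}. In \cite{Sch24,Sch25} he uses them to rotate level sets by particular elements of $G_h$. Earlier, Chekanov--Schlenk \cite[Theorem 1.5]{CS} realized shifts by values of $\omega-hc_1$ for sufficiently small tori in a Darboux chart. To reach all admissible maps we add two tools. The first is a way to extend probes through the region where small blow-ups would block them. The second is a version of the Picard--Lefschetz twist along a Lagrangian disk which acts on a whole level set. For the monodromy of monotone fibres, see \cite{ASW}. The analogue of Theorem~\ref{thm:main2} for loops of Lagrangians that need not be Hamiltonian is studied in \cite{BCL}.

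\subsection{Structure of the paper}

Section~\ref{sec:comb} lists the admissible maps and deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:main2}. The two directions of Theorem~\ref{thm:main2} are proved in Sections~\ref{sec:obs} and~\ref{sec:con}. Section~\ref{sec:app} proves the corollaries, and Section~\ref{sec:q} discusses what remains open.

\section{Admissible maps}\label{sec:comb}

\subsection{Shrinking the polygon}

The following picture is well known, see for example \cite[Section 3]{Sch25}. A $k$-edge satisfies $\xi_{i-1}+\xi_{i+1}=-k\xi_i$, and its length in $\Delta_t$ has derivative $-(k+2)$. For $t<M$, let $I_t$ index the edges of $\Delta_t$, and put $\Delta^t=\{\ell_i\geqslant0\text{ for all }i\in I_t\}$.

\begin{lemma}\label{lem:shrink}
\begin{enumerate}
\item For $t<M$, the polygons $\Delta_t$ and $\Delta^t$ are Delzant with the same normal fan, and $I_t=\{i\mid\eps_i>t\}$. Edges contracted at the same time $t<M$ are not adjacent.
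\item One obtains $\Delta$ from $\Delta^t$ by successively chopping off corners of sizes $\eps_i\leqslant t$, in decreasing order. If $\eps_i\leqslant t$, then $\ell_i\geqslant2t-\eps_i$ on $\Delta_t$.
\item Suppose $\Delta_M$ is a segment and $t$ is close to $M$. Then $\Delta_t$ has two edges parallel to $\Delta_M$. At each end they are joined either by one $0$-edge (a \emph{simple end}) or by two $(-1)$-edges (a \emph{double end}).
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_1$ be the first time at which an edge length vanishes. Only edges with $k\geqslant-1$ shrink. Across a $k$-edge with $k\geqslant0$, the normal turns by at least $\pi$ from one neighbour to the other. Across two adjacent $(-1)$-edges it turns by exactly $\pi$.

If $t_1<M$, a maximal chain of vanishing edges collapses to a vertex of $\Delta_{t_1}$, where the normal turns by less than $\pi$. So the chain is a single $(-1)$-edge, and $\ell_i=\ell_{i-1}+\ell_{i+1}-t_1$. Blowing down these edges gives a Delzant polygon with the same sets $\Delta_t$ for $t\geqslant t_1$. Induction proves (1) and (2). In (3), the normal turns by exactly $\pi$ at each end.
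\end{proof}

\begin{lemma}\label{lem:three}
Every Delzant polygon has at least three edges with $k\geqslant-1$.
\end{lemma}

\begin{proof}
The convex hull of the normals contains $0$ in its interior and has at least three vertices. If $k\leqslant-2$, then $\xi_i$ lies in the convex hull of $0,\xi_{i-1},\xi_{i+1}$, so it is not one of these vertices.
\end{proof}

\subsection{The list}

Let $h<M$. By Lemma~\ref{lem:shrink}, a point of $\partial\Delta_h$ has $\#_d=1$ if it is not a vertex. It has $\#_d=3$ if an edge is contracted to it at time $h$, and $\#_d=2$ at the other vertices. Put $K_h=H_2(X)\cap\Z^{I_h}$. This is the second homology of the toric manifold with polygon $\Delta_h$, whose symplectic class is $\omega-hc_1$. It is generated by the toric spheres, so
\begin{equation}\label{eq:G}
(\omega-hc_1)(K_h)=G_h .
\end{equation}
Suppose $x$ is interior to the edge $j$ of $\Delta_h$, and let $j'$ be the preceding edge of $\Delta_h$. Put $D_x=D_j$ and $V_x=D_{j'}-D_j$. Then $u(x)=\omega(V_x)$ is the distance of $x$ from the initial vertex of its edge, so it represents $s(x)$.

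If $\Delta_M$ is a segment, let $\lambda$ be its length and let $u\in[0,\lambda]$ be the distance from its left end. Let $D_\pm$ belong to the two parallel edges. Let $D_L$ and $D_R$ belong to an edge at the left and at the right end.

\begin{proposition}\label{prop:list}
Let $\Phi$ be admissible from $x$ to $y$, and let $h=d(x)$.
\begin{enumerate}
\item If $h<M$ and $\#_d(x)=1$, then $\Phi(D_x)=D_y$ and $\Phi(V_x)=\sigma V_y+A-c_1(A)D_y$, where $\sigma=\pm1$ and $A\in K_h$ satisfy
\[
u(x)=\sigma u(y)+(\omega-hc_1)(A).
\]
Every such pair $(\sigma,A)$ defines an admissible map.
\item If $h<M$ and $\#_d(x)=2$, then $\Phi$ is given by one of the two bijections $\cD(x)\to\cD(y)$.
\item If $h<M$ and $\#_d(x)=3$, then $y=x$, and $\Phi$ fixes the class of the contracted edge. It fixes or exchanges the other two elements of $\cD(x)$.
\item If $x$ is interior to the segment $\Delta_M$, then $\Phi$ permutes $D_\pm$. For some $k\in\Z$, either $y=x$ and $\Phi(D_L)=D_L+k(D_+-D_-)$, or both ends are simple, $u(y)=\lambda-u(x)$ and $\Phi(D_L)=D_R+k(D_+-D_-)$.
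\item If $x$ is a double end of $\Delta_M$, then $y=x$ and $\Phi$ is the identity. If $x$ is a simple end, then so is $y$, and $\Phi$ permutes $D_\pm$ and matches the remaining elements of $\cD(x)$ and $\cD(y)$.
\item If $\Delta_M=\{x\}$, then $\Phi$ acts on $\cD(x)$ by a product of transpositions $(D_i\,D_j)$. For each of these there is $v\in\Z^2$ with $\langle v,\xi_i\rangle=1$, $\langle v,\xi_j\rangle=-1$, and $\langle v,\xi_k\rangle=0$ for the other $D_k\in\cD(x)$.
\end{enumerate}
In cases (2)--(6), the map $\Phi$ is determined by $x$, $y$ and its action on first homology.
\end{proposition}

\begin{proof}
By (A1), $\Phi$ is determined by its values on two classes whose boundaries form a basis of $\Z^2$. This gives (2).

In (1), condition (A4) gives $\Phi(V_x)\in\Z^{I_h}$. The rest expresses invertibility and (A2), and the computation can be reversed.

If $D_i\in\cD(x)$ and $\eps_i\leqslant h$, then (A3) and (A4) force $\Phi(D_i)=D_i\in\cD(y)$. This gives (3) and the first part of (5). The second part of (5) holds because $D_++D_-\in H_2(X)$ is fixed.

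In (4), condition (A4) gives $\Phi(D_L)=pD_L+qD_R+k_+D_++k_-D_-$, with $p=1$ if the left end is double and $q=0$ if the right end is double. Invertibility gives $p-q=\pm1$. Condition (A2) gives $p+q+k_++k_-=1$ and $u(x)=pu(y)+q(\lambda-u(y))$. Since $0<u(x),u(y)<\lambda$, the only solutions are $(p,q)=(1,0)$ and $(0,1)$.

In (6), suppose $\Phi(D_i)=D_j$ with $j\neq i$. By (A1), the coefficients of $\xi_i$ and $\xi_j$ agree in every linear relation among the normals belonging to $\cD(x)$. So their difference factors through a functional $v$ on $\Z^2$.

The last assertion can be read off from the list.
\end{proof}

In Section~\ref{sec:con} we will see that all maps in (2)--(6) occur. Theorem~\ref{thm:main} then follows from Theorem~\ref{thm:main2}, Proposition~\ref{prop:list} and \eqref{eq:G}.

\section{Obstructions}\label{sec:obs}

By \cite[Theorems B and 4.7]{Bre}, a Hamiltonian diffeomorphism mapping $T(x)$ to $T(y)$ satisfies (A1)--(A3). The next statement gives (A4).

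\begin{proposition}\label{prop:obs}
Let $\phi$ be a symplectomorphism of $X$ which acts trivially on $H_2(X)$ and maps $T(x)$ to $T(y)$. If $\eps_i\leqslant\min\{d(x),d(y)\}$, then $C_i\cdot\phi_*a=C_i\cdot a$ for all $a\in H_2(X,T(x))$.
\end{proposition}

\subsection{Preparations}

Put $\eps=\min_i\eps_i$ and assume $\eps\leqslant\min\{d(x),d(y)\}$. Give $L=T(x)$ a flat metric. Then $W=X\setminus L$ has a negative cylindrical end over the unit cotangent bundle of $L$. The closed Reeb orbits are non-contractible, and they form one circle for each non-zero class in $H_1(L)$. We take the end disjoint from all $C_j$ and $\phi^{-1}(C_j)$.

Choose compatible almost complex structures $J_0,J_1$ on $W$ which agree and are cylindrical on the end. We require that all $C_j$ are $J_0$-holomorphic and all $\phi^{-1}(C_j)$ are $J_1$-holomorphic. Join them by a path $J_t$ which is constant on the end and generic elsewhere for $0<t<1$.

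A \emph{curve} will be a non-constant holomorphic sphere in $W$ of finite energy with $k\geqslant0$ punctures. It defines a class in $H_2(X,L)$, and hence has an area and an even Maslov index $\mas$. We use three standard facts.
\begin{itemize}
\item[(H1)] A sequence of curves of bounded area has a subsequence converging to a holomorphic building of genus zero \cite{BEHWZ,CM}. The classes of the top level components add up to the class of the sequence. In particular, such curves represent finitely many classes.
\item[(H2)] A curve has index $\mas+k-2$ \cite[Section 3]{DGI}. The pairs $(t,u)$ with $u$ simple and $0<t<1$ are cut out transversely, and form a manifold of dimension $\mas+k-1$. The non-immersed ones have codimension two, by transversality of the $1$-jet evaluation. See \cite{OZ} and \cite[\S4.6]{WenL}, and \cite[Section 4]{HT} for the punctured setting.
\item[(H3)] If all asymptotic orbits are fixed, the index drops to $\mas-2$ and all punctures are odd. By \cite[Theorem 1]{Wen}, the linearized operator then has a kernel of dimension $\max\{\mas-2,2Z\}$ modulo automorphisms, where $Z$ counts critical points. So its cokernel has even dimension, and it vanishes if $u$ is immersed and $\mas>0$.
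\end{itemize}

\begin{lemma}\label{lem:area}
For $t\in\{0,1\}$, punctured curves have area at least $\eps$. For $0<t<1$, closed curves have area at least $\eps$.
\end{lemma}

\begin{proof}
By positivity of intersections with the $C_j$, a punctured $J_0$-curve has class $\sum m_jD_j\neq0$ with $m_j\geqslant0$. So its area is at least $d(x)$. For $J_1$, the same argument gives the bound $d(y)$.

Let $A$ be the class of a simple closed $J_t$-curve with $0<t<1$. Then $c_1(A)\geqslant1$ by (H2), and $A^2\geqslant-1$ by adjunction. The polygons $\Delta_r$ with $r<\eps$ define a deformation $\omega_r$ of $\omega$ in the classes $[\omega]-rc_1$. If $A^2\geqslant0$, then $\omega_r(A)$ never vanishes, because $b_2^+(X)=1$. If $A^2=-1$, then $A$ is an exceptional class. Its Gromov--Witten invariant is non-zero, so $\omega_r(A)>0$. In both cases $\omega(A)>rc_1(A)\geqslant r$ for all $r<\eps$.
\end{proof}

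\subsection{Small exceptional spheres}

\begin{lemma}\label{lem:none}
For no $t$ is there a punctured curve with $\mas>0$ and area less than $\eps$.
\end{lemma}

\begin{proof}
Suppose there is one. Among all such curves, for all $t$, choose one of minimal area $a$, and then with a minimal number $k$ of punctures. It is simple. Let $\cM$ be the space of pairs $(t,u)$ for which $u$ has the same class and the same homology classes of asymptotic orbits as this curve.

We claim that $\cM$ is compact. Consider a limit building. By Lemma~\ref{lem:area} it occurs at a time $0<t<1$ and has no closed top component. Some top component has $\mas>0$. By minimality of $a$, it is simple and it is the only top component. It has $k'\geqslant k$ punctures. Since the genus is zero, these are attached to $k'$ disjoint sub-buildings, each with one positive end. Each of them has a negative end, because the orbits are non-contractible. Hence $k'=k$ and each has exactly one negative end. Its two ends are homotopic, so they have equal action and the sub-building is trivial. This proves the claim.

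Thus $\cM$ is a closed manifold. Recording $t$ and the asymptotic orbits gives a map
\[
\ev\colon\cM\to(0,1)\times(S^1)^k .
\]
The corank of $d\ev$ at $(t,u)$ is the dimension of the cokernel in (H3), so it is even. By (H2) the space $\cM$ contains an immersed curve, at which the corank is zero. So the image of $\ev$ has interior points. Choose a path transverse to $\ev$ from such a point to a point outside the compact image. Over this path the corank is at most one, and hence zero. So the image of $\ev$ meets the path in a set that is both open and closed, a contradiction.
\end{proof}

\begin{lemma}\label{lem:isotopy}
If $\eps_i=\eps$, then $C_i$ and $\phi^{-1}(C_i)$ are isotopic through embedded symplectic spheres in $W$.
\end{lemma}

\begin{proof}
The class $E=[C_i]=[\phi^{-1}(C_i)]\in H_2(X)$ is exceptional and has area $\eps$. For each $t$ there is at most one $J_t$-sphere in $W$ in this class, and it is embedded and automatically regular. So it suffices to show that these spheres form a compact set.

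Suppose a limit building has a punctured top component. Then it has at least two, since otherwise some sub-building would have one positive end and no negative end. So all top components have area less than $\eps$. By Lemma~\ref{lem:area}, we have $0<t<1$ and all of them are punctured. Their Maslov indices add up to $2$, which contradicts Lemma~\ref{lem:none}.

Hence every limit is a closed nodal curve. For $0<t<1$ it is irreducible by Lemma~\ref{lem:area}. For $t=0$ it contains $C_i$, since $E\cdot E<0$, and so it equals $C_i$ for area reasons. The case $t=1$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obs}]
We use induction on $N$. Lemma~\ref{lem:isotopy} proves the claim for all $i$ with $\eps_i=\eps$. If $\eps=M$ we are done, so let $\eps<M$ and fix one such $i$.

The isotopy of Lemma~\ref{lem:isotopy} extends to a Hamiltonian isotopy supported away from $L$. So we may assume $\phi(C_i)=C_i$. The group of area-preserving diffeomorphisms of $S^2$ and the space of maps $S^2\to S^1$ are connected. After a further isotopy supported near $C_i$, we may therefore assume that $\phi$ is the identity near $C_i$.

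Let $Y$ be the toric blow-down of $C_i$. The set $X\setminus C_i$ is equivariantly symplectomorphic to the complement of a closed ball in $Y$. Extending by the identity, we get a symplectomorphism of $Y$ which maps the fibre over $x$ to the fibre over $y$. It induces the restriction of $\phi_*$ to the span of the $D_j$ with $j\neq i$, and so it acts trivially on $H_2(Y)$. The blow-down does not decrease $d$ and does not change the other $\eps_j$. By induction, the claim for the remaining edges holds on this span. It holds trivially on $H_2(X)$, and these two subgroups generate $H_2(X,L)$.
\end{proof}

\section{Constructions}\label{sec:con}

\subsection{Adapted fibrations}

We use almost toric fibrations as in \cite{Sym,Eva}. A nodal trade at a vertex, or a nodal slide along a segment of an eigenline, can be carried out on the fixed manifold $(X,\omega)$. It deforms the fibration only over an arbitrarily small neighbourhood of the vertex or the segment. See \cite[Proposition 6.2, Theorem 6.5]{Sym}, \cite[proof of Theorem 8.10]{Eva} and \cite[Theorem 2.30]{Sch25}. We keep $\Delta$ as the underlying space of the base, so that only its integral affine structure changes. The words \emph{level}, \emph{above} and \emph{below} refer to $d$.

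The next lemma is the part of Schmitz's canonical form \cite{Sch25} that we need.

\begin{lemma}\label{lem:adapted}
Let $t_*\in(0,M)$ differ from all $\eps_i$. There is an almost toric fibration $f\colon X\to\Delta$ with the following properties.
\begin{enumerate}
\item It equals $\mu$ outside an arbitrarily small neighbourhood of the graph $\Gamma$ traced by the vertices of $\Delta_t$ for $0\leqslant t\leqslant t_*$.
\item The function $d$ is integral affine on $\{d\leqslant t_*\}$. For each $i$ with $\eps_i<t_*$ there is a \emph{parked node} on level $\eps_i$, whose eigenline runs along that level.
\item The other nodes, called \emph{corner nodes}, lie slightly above the vertices of $\Delta_{t_*}$, one on each bisector.
\end{enumerate}
\end{lemma}

\begin{proof}
Trade every vertex for a node, and slide the nodes up the bisectors $\{\ell_i=\ell_{i+1}\}$. Across a segment that a node has traversed, $\min\{\ell_i,\ell_{i+1}\}$ becomes integral affine.

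It remains to pass a contraction. In suitable coordinates $\ell_{i-1}=x_1$, $\ell_{i+1}=x_2$ and $\ell_i=x_1+x_2-\eps_i$. Two nodes approach $p=(\eps_i,\eps_i)$ along the lines $x_2=\eps_i$ and $x_1=\eps_i$. Slide the first slightly beyond $p$, where it is parked. Near $p$, the functions $\ell'=\min\{\ell_{i-1},\ell_i\}$ and $\ell_{i+1}$ are now integral affine coordinates, and $d=\min\{\ell',\ell_{i+1}\}$. The eigenline of the second node is $\{\ell'=\ell_{i+1}\}$. Above $p$ this is the bisector of the new vertex, along which we continue.
\end{proof}

The levels below $t_*$ are closed straight lines, so parked nodes can be slid around them freely. Consider two straight lines transverse to these levels. The length of an arc of level $t$ between them is a piecewise affine function of $t$. A parked node on the arc at level $\eps_i$ contributes a term $-(\eps_i-t)$ for $t<\eps_i$, and there are no other breaks.

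\subsection{Probes}

By a \emph{probe} in an almost toric base we mean an embedded straight segment whose ends meet the boundary integrally transversely. We allow nodes on it if their eigenlines run along it. The following is the argument of \cite[Theorem A]{Bre}.

\begin{lemma}\label{lem:probe}
Suppose an initial and a final segment of a probe have equal length and contain no nodes. Then a Hamiltonian diffeomorphism maps the fibre over the inner endpoint of the first segment to the fibre over that of the second. On first homology, it preserves the class annihilating the direction of the probe. It sends the class collapsing at the first end to the class collapsing at the second.
\end{lemma}

\begin{proof}
An integral affine function vanishing on the probe generates a circle action near its preimage. The reduced space is a sphere with one singular point for each node. The two segments give disks of equal area which avoid these points. Move one disk onto the other by a Hamiltonian isotopy supported away from the singular points, and lift the isotopy.
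\end{proof}

Let $f$ be as in Lemma~\ref{lem:adapted}, possibly modified by slides above level $t_*$. Let $\sigma_0\subset\{d\geqslant t_*\}$ be an embedded straight segment whose endpoints lie on level $t_*$, and at which $d$ has slope $\pm1$ along $\sigma_0$. Suppose that all nodes on $\sigma_0$ have their eigenlines along it. Prolong $\sigma_0$ downwards by two \emph{legs}. For $t$ slightly below $t_*$, the legs cut level $t$ into two arcs whose lengths are affine functions $\lambda_1(t),\lambda_2(t)$. We extend these functions affinely to $t=0$.

\begin{lemma}\label{lem:legs}
If $\lambda_1(0),\lambda_2(0)>0$, then after sliding the nodes below level $t_*$, the segment $\sigma_0$ extends to a probe with no nodes on its legs.
\end{lemma}

\begin{proof}
We treat the parked nodes in decreasing order of level and place each on one of the two arcs. Placing a node of level $\eps_i$ on an arc subtracts $\eps_i-t$ from its length function. In particular it lowers the value at $t=0$ by $\eps_i$.

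Just before this step, $\lambda_1(0)+\lambda_2(0)$ is the perimeter of the polygon from which the corner of size $\eps_i$ is chopped in Lemma~\ref{lem:shrink}. Both edges at that corner are longer than $\eps_i$, so the perimeter exceeds $2\eps_i$. Hence one of the two values exceeds $\eps_i$, and we place the node on that arc. Both functions then stay positive at $t=0$ and at $t=\eps_i$, and therefore in between. So the legs never meet. They reach the boundary with slope one.
\end{proof}

In the next two proofs we use the following observation. By Section~\ref{sec:obs}, every Hamiltonian diffeomorphism between toric fibres induces an admissible map. By Proposition~\ref{prop:list}, it then suffices to follow its action on first homology.

\begin{proposition}\label{prop:vertex}
All maps in cases (2) and (3) of Proposition~\ref{prop:list} are induced by Hamiltonian diffeomorphisms.
\end{proposition}

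\begin{proof}
Take $t_*<h$ close to $h$, with the corner nodes below level $h$, and put $Q=\Delta^{t_*}$. For a set $O$ of edges of $Q$, let $\lambda_O(t)$ be the affine function giving their total length in $\Delta_t$ for $t$ near $t_*$. Then $\lambda_O(0)$ is their length in $Q$.

By Lemma~\ref{lem:three} we can fix three edges of $Q$ with $k\geqslant-1$. Each of them satisfies $\lambda(0)\geqslant\lambda(h)+h\geqslant h$. It follows that
\begin{equation}\label{eq:outer}
\lambda_O(0)>2h\quad\text{if $O$ contains two of the three edges and $\lambda_O(h)>0$.}
\end{equation}
Indeed, either $O$ contains a further edge, or $\lambda_O(0)\geqslant\lambda_O(h)+2h$.

In case (3), let the edge $i$ be contracted to $x$, and let $\sigma_0=\{\ell_i=h\}\cap\Delta_{t_*}$. Put $I=\{i\}$ and let $O$ consist of all other edges of $Q$. The two arcs have lengths
\begin{equation}\label{eq:arcs}
\lambda_I(t)+2(h-t)\qquad\text{and}\qquad\lambda_O(t)-2(h-t).
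\end{equation}
By \eqref{eq:outer} and Lemma~\ref{lem:legs} we get a probe with midpoint $x$. It exchanges $\xi_{i-1}$ and $\xi_{i+1}$, as required.

In case (2), first park one node for each edge contracted at time $h$, as in the proof of Lemma~\ref{lem:adapted}. Keep the other nodes below level $h$. Let $v_1,\dots,v_n$ be the vertices of $\Delta_h$, and let $L_1,\dots,L_n$ be the fibres over them. If $\#_d(v_j)=2$, then $L_j=T(v_j)$. Near every $v_j$, the function $d$ is the minimum of two integral affine coordinates. Their differentials $\xi_j^-,\xi_j^+$ belong to the incoming and the outgoing edge, and form a positive basis of $H_1(L_j)$.

Let $j\neq k$. The tracks of the corner nodes below $v_j$ and $v_k$ divide the edges of $Q$ into two arcs $I$ and $O$. We name them so that $O$ contains two of the three chosen edges. Exchanging $j$ and $k$ if necessary, $I$ runs from $v_j$ to $v_k$. Slide all other corner nodes above level $h$, which does not affect $L_j$ and $L_k$.

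The arc of level $h$ from $v_j$ to $v_k$ is now straight. Beyond both endpoints, its straight continuation descends with slope one. Let $\sigma_0$ be this segment, continued down to level $t_*$. The arc lengths are again given by \eqref{eq:arcs}, so $\sigma_0$ extends to a probe. Both $v_j$ and $v_k$ are at distance $h$ from the ends, and any nodes on the probe lie between them. Lemma~\ref{lem:probe} gives a Hamiltonian diffeomorphism mapping $L_j$ to $L_k$ with $\xi_j^\pm\mapsto\xi_k^\mp$.

So any two distinct $L_j$ are related by a map which reverses the orientation of first homology. Since $n\geqslant3$, compositions give maps of both orientation types from any $L_j$ to any $L_k$, including $k=j$. These realize the two bijections in case (2).
\end{proof}

\begin{proposition}\label{prop:top}
All maps in cases (4)--(6) of Proposition~\ref{prop:list} are induced by Hamiltonian diffeomorphisms.
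\end{proposition}

\begin{proof}
Take $t_*$ close to $M$ and put $Q=\Delta^{t_*}$. In each case, $\sigma_0$ will be the intersection of $\Delta_{t_*}$ with a line.

In case (6), take the line through $x$ in direction $v$. It is a symmetric probe of $Q$, and $\lambda_1(0),\lambda_2(0)$ are the lengths of the two arcs into which it cuts $\partial Q$. So Lemma~\ref{lem:legs} applies, and we obtain the transposition $(D_i\,D_j)$. If $\Delta_M$ is a segment with two simple ends, the same reasoning applies to the line containing it. This gives a map from each point of $\Delta_M$ to its mirror image, which fixes $\xi_\pm$ and sends $\xi_L$ to $\xi_R$.

Now choose coordinates with $\Delta_M=[0,\lambda]\times\{0\}$, $\ell_\pm=M\mp x_2$ and $\ell_L=M+x_1$. At a double left end we may take the second edge to be given by $M+x_1+x_2$. Let $x=(u,0)$ with $0<u<\lambda$, and take the line through $x$ in direction $(k,1)$ for any $k\in\Z$. Here $t_*$ is chosen after $k$.

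On level $M-r$, the legs pass through $x\pm r(k,1)$. The left arc has length $2u+4r$ at a simple end and $2u+3r$ at a double end, independently of $k$. The same holds on the right with $\lambda-u$ in place of $u$. These lengths are positive at $r=M$, so we obtain a probe with midpoint $x$. It exchanges $\xi_\pm$ and sends $\xi_L$ to $\xi_L+k(\xi_+-\xi_-)$. The same computation applies at a simple left end, with $u=0$ and $k=0$, and by symmetry at a simple right end. Together with the mirror map, these maps generate all those in cases (4) and (5).
\end{proof}

\subsection{Twists}

It remains to treat case (1). Let $x,y$ be non-vertex points of $\partial\Delta_h$, where $h<M$. Apply Lemma~\ref{lem:adapted} with $t_*$ slightly above $h$, so that $T(x)$ and $T(y)$ are fibres of $f$.

The function $H=d\circ f$ generates a circle action on $\{H<t_*\}$. Its fixed set consists of the torus $\{H=0\}$ and one point for each parked node. The quotient of $\{H=h\}$ is a torus. Let $\Sigma$ be the complement in this torus of the fixed points on level $h$. An embedded circle $\gamma\subset\Sigma$ lifts to a Lagrangian torus $L_\gamma\subset\{H=h\}$. Write $T(x)=L_{\gamma_x}$ and $T(y)=L_{\gamma_y}$.

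Let $\DD_r\subset\C$ be the closed round disk of area $r$.

\begin{definition}
A \emph{thimble} is an embedded Lagrangian disk $V\subset X$ with the following property. For some $h'\in(h,t_*)$ there is an embedding of $S=S^1\times\DD_{h'}$ into $X$, equivariant for the rotation of $\DD_{h'}$, such that $H=\pi|z|^2$ on $S$ and
\[
V\cap\{H\leqslant h'\}=S^1\times(\DD_{h'}\cap\R_{\geqslant0}).
\]
We write $\gamma_V\subset\Sigma$ for the image of $V\cap\{H=h\}$.
\end{definition}

\begin{lemma}\label{lem:twist}
Let $V$ be a thimble. There are arbitrarily small contractible neighbourhoods $\cN$ of $V\cup S$, meeting $\{H=h\}$ in the preimage of an annulus around $\gamma_V$, with the following property. Some Hamiltonian diffeomorphism $\tau_V$ supported in $\cN$ preserves $H$ and the circle action on $\{H\leqslant h\}$, and induces a Dehn twist about $\gamma_V$ on $\Sigma$.
\end{lemma}

\begin{proof}
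The circles $S^1\times\{z\}$ lie in level sets of $H$ and in rotated copies of $V$. So they are the characteristics of $S$. By the equivariant coisotropic neighbourhood theorem, a neighbourhood of $S$ has the form $(-\delta,\delta)\times S^1\times\DD_{h'}$, with coordinates $(p,\theta,z)$, symplectic form $dp\wedge d\theta+\omega_\C$ and $H=\pi|z|^2$.

Away from $z=0$, these coordinates identify a neighbourhood of the annulus $V\cap S$ with part of its cotangent bundle. Extend them to a Weinstein neighbourhood of the rest of $V$, and extend the rotation in $\theta$ to a rotation of the disk $V$. Then $p$ extends to the moment map of a second circle action near $V\cup S$. This action has a single fixed point $o$, of weights $(1,-1)$.

Its reduced space at $p=0$ is a neighbourhood of the union of $\DD_{h'}$ with an arc leading to $o$. After shrinking $\delta$, we get an invariant neighbourhood $\cN$ whose reduced spaces $\Omega_p$, for $|p|<\delta$, are open disks. Each contains $\DD=\DD_{h''}$ for a fixed $h''\in(h,h')$, and each is smooth except at $o\in\Omega_0$. We choose $\cN$ so thin that $\cN\cap\{H\leqslant h\}=(-\delta,\delta)\times S^1\times\DD_h$.

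The surface $\Omega_0\setminus\{o\}$ is symplectomorphic to a punctured round disk. Rotating about the puncture gives a loop of symplectic embeddings of $\DD$ which is based at the inclusion and winds once around $o$. This loop persists in $\Omega_p$ for small $|p|$. The space of symplectic embeddings of $\DD$ into a larger open disk is homotopy equivalent to a circle, detected by the derivative at the centre. After precomposing with a loop of rotations of $\DD$, our loop is therefore contractible in $\Omega_p$ for $p\neq0$. Contract it separately for $p>0$ and for $p<0$. We obtain a smooth family of loops $e_{t,p}\colon\DD\to\Omega_p$ which avoid $o$ and are constant for $|p|$ near $\delta$.

Generate $t\mapsto e_{t,p}$ by Hamiltonians supported near the moving disk and vanishing for $|p|$ near $\delta$. Regard them as an invariant, compactly supported Hamiltonian on $\cN$, and let $\tau_V$ be its time-one map. On $(-\delta,\delta)\times S^1\times\DD$, this map commutes with the rotation in $\theta$ and fixes $p$ and $z$. Being symplectic, it has the form
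\[
(p,\theta,z)\mapsto(p,\theta+g(p),z),
\]
where $g$ takes values in $\R/\Z$ and vanishes near $\pm\delta$. The degree of $g$ is, up to sign, the Euler number of the second circle action over the sphere $(t,p)\mapsto e_{t,p}(0)$. This sphere links $o$ once, so the degree is $\pm1$.
\end{proof}

\subsection{The remaining case}

We first set up the homology classes and the thimbles that we need.

\smallskip
\noindent\emph{Homology classes.} Join an orbit in $L_\gamma$ to $\{H=0\}$ by a path of orbits along which $H$ decreases. This gives a disk, whose class $D\in H_2(X,L_\gamma)$ does not depend on the path. For $\gamma=\gamma_x$ it is $D_x$, and likewise for $y$. In the same way, each isolated fixed point gives a sphere $E_i$ with a well-defined class in $H_2(X\setminus L_\gamma)$. These spheres satisfy $E_i\cdot E_j=-\delta_{ij}$.

We can take the $E_i$ over a small neighbourhood of $\Gamma$. For $j\in I_h$, the class $D_j$ is represented over a path which avoids that neighbourhood. It runs through $\Delta_h$ to the edge $j$, and then down through the region where $\ell_j$ is the unique minimum. Hence $E_i\cdot D_j=0$. Comparing ranks, we find for $L=T(x)$ and $L=T(y)$ that
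\begin{equation}\label{eq:perp}
\{a\in H_2(X,L)\mid E_i\cdot a=0\text{ for all }i\}=\Z^{I_h}.
\end{equation}
In particular $H_2(X)=K_h\oplus\langle E_i\rangle$. These facts persist under nodal slides that avoid $x$ and $y$.

\smallskip
\noindent\emph{Position of the nodes.} Renumber the edges of $\Delta_h$ counterclockwise as $[v_j,v_{j+1}]$ for $j=1,\dots,n$, with $x$ on the first edge. If $y$ lies on the same edge, we may assume that it does not precede $x$, and we slide all nodes of level $h$ into the interval $(v_1,x)$. Otherwise, we slide those on the counterclockwise arc from $y$ to $x$ into $(v_1,x)$, and the others to points just after $v_2$. No node crosses $x$ or $y$.

Let $a_j\subset\Sigma$ be the circle over $v_j$. We have arranged the following.
\begin{itemize}
\item[(P1)] Each of $\gamma_x$ and $\gamma_y$ is isotopic in $\Sigma$ to some $a_j$.
\item[(P2)] There are no nodes on the edges $3,\dots,n$.
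\end{itemize}

\smallskip
\noindent\emph{Thimbles.} The eigenline of the corner node above $v_j$ descends with slope one to the boundary. After small slides below level $h$, it meets no other node. The vanishing cycles over it sweep out a thimble $V_j$ with $\gamma_{V_j}=a_j$.

A further thimble $U$ is given by a Lagrangian section of $f$, which we construct as follows. The regular points in each interior fibre form a connected set, and $\Int\Delta$ retracts onto a tree containing the nodes. So $f$ has a smooth section through regular points. We may assume that its angle coordinates extend smoothly to $\partial\Delta$. The pull-back of $\omega$ is then exact on the closed disk, and a fibrewise translation by a primitive makes the section Lagrangian. It is transverse to the orbits and meets each at most once, so it is a thimble. The circle $b=\gamma_U$ meets every $a_j$ transversely in one point.

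\smallskip
\noindent\emph{Moves.} A \emph{move} from $\gamma$ to $\gamma'$ is a product $w$ of twists $\tau_V^{\pm1}$ together with an isotopy in $\Sigma$ from $w(\gamma)$ to $\gamma'$. Moves can be composed and inverted. A move induces an isomorphism $H_2(X,L_\gamma)\to H_2(X,L_{\gamma'})$. This isomorphism fixes $H_2(X)$ and $D$, and it preserves the Maslov index and the intersection numbers with the $E_i$. It need not preserve area.

Let $\cV_\gamma\subset H_2(X,L_\gamma)$ be the set of classes of Maslov index zero which are orthogonal to all $E_i$ and whose boundary projects to a generator of $H_1(\gamma)$. The group $K_h$ acts on $\cV_\gamma$ by $\alpha\mapsto\alpha+A-c_1(A)D$. There are two orbits, one for each generator, and the action commutes with moves. For a thimble $V$, the Lagrangian disk $V\cap\{H\geqslant h\}$ defines classes $\pm[V]\in\cV_{\gamma_V}$. Write $(\gamma,\alpha)\sim(\gamma',\alpha')$ if some move from $\gamma$ to $\gamma'$ sends $\alpha$ to $\alpha'$.

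\begin{lemma}\label{lem:moves}
All pairs $(a_j,\alpha)$ with $1\leqslant j\leqslant n$ and $\alpha\in\cV_{a_j}$ are equivalent.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:braid}
(a_j,[V_j])\sim(b,[U])\sim(a_j,-[V_j]).
\end{equation}
Let $\Sigma'\subset\Sigma$ be a one-holed torus neighbourhood of $a_j\cup b$, and let $N'\cong\Sigma'\times S^1$ be its preimage in $\{H=h\}$. Choose $\tau_{V_j}$ and $\tau_U$ to induce right-handed twists supported in $\Sigma'$. The two maps $w=\tau_{V_j}\tau_U$ and $w=\tau_{V_j}^{-1}\tau_U^{-1}$ send $a_j$ to curves isotopic to $b$ in $\Sigma'$, with opposite orientations.

For $\beta\in H_2(X,N')$, the class $\tau_U\beta-\beta$ comes from $H_2(\cN,\cN\cap N')$, where $\cN$ is the neighbourhood in Lemma~\ref{lem:twist}. Since $\cN$ is contractible and $\cN\cap N'\simeq T^2$, that group is generated by $[U]$ and $D$. The same holds for $V_j$. So $w[V_j]$ lies in the span of $[U]$, $[V_j]$ and $D$. Its boundary and its Maslov index force $w[V_j]=\pm[U]$, with opposite signs for the two choices of $w$. The map $H_2(X,L_b)\to H_2(X,N')$ is injective, because $H_2(N',L_b)$ is generated by the torus $L_{a_j}$, which is null-homologous in $X$. This proves \eqref{eq:braid}.

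Now let $j\geqslant3$. By (P2) we can move $a_{j+1}$ along the edge $j$ to $a_j$. This isotopy sends $[V_{j+1}]$ to $\pm[V_j]+A_j-c_1(A_j)D$ for some $A_j\in K_h$. By \eqref{eq:braid}, the action of $A_j$ preserves the equivalence class of $(b,[U])$. It remains to show that $A_3,\dots,A_n$ generate $K_h$.

Choose $t\in(h,t_*)$, and let $Z$ be the symplectic cut of $\{H\geqslant t\}$. Its almost toric base is $\Delta_t$ with a nodal trade at each vertex, so $Z$ is the toric manifold of $\Delta_t$. Collapsing $\{H\leqslant t\}$ onto the boundary torus of $Z$ gives a map $\kappa\colon X\to Z$ of degree one, which kills the $E_i$. Hence $\kappa_*\colon K_h\to H_2(Z)$ is onto. Both groups are free of rank $n-2$, so it is an isomorphism.

The class $\kappa_*A_j$ is represented by the vanishing disks at two consecutive vertices, together with the annulus between them in the boundary torus. Undoing the nodal trades, we see that it is, up to sign, the class of the toric sphere over the edge $j$. The spheres over the edges $3,\dots,n$ form a basis of $H_2(Z)$, because the two remaining normals form a basis of $\Z^2$.
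\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Necessity was shown in Section~\ref{sec:obs}. By Propositions~\ref{prop:vertex} and~\ref{prop:top}, it remains to realize an admissible map $\Phi$ in case (1) of Proposition~\ref{prop:list}.

By \eqref{eq:perp} we have $V_x\in\cV_{\gamma_x}$ and $\Phi(V_x)\in\cV_{\gamma_y}$. By (P1) and Lemma~\ref{lem:moves}, some move from $\gamma_x$ to $\gamma_y$ sends $V_x$ to $\Phi(V_x)$. It also fixes $H_2(X)$ and $D$, so it induces $\Phi$. Let it consist of $w$ and an isotopy $\gamma_t$ from $w(\gamma_x)$ to $\gamma_y$. Let $F(t)$ be the signed area swept out in $\Sigma$ up to time $t$. Both $w$ and $\Phi$ preserve area, so $F(1)=0$.

The circles $\gamma_t$ are non-separating. So there is a compactly supported symplectic flow $\psi_r$ on $\Sigma$ whose flux through them is $r$. The isotopy $\psi_{-F(t)}(\gamma_t)$ is exact, and it is homotopic to $\gamma_t$ with fixed endpoints. Its lift to $X$ is an exact Lagrangian isotopy, since the class $D$ has area $h$ throughout. It is therefore induced by a Hamiltonian isotopy of $X$. Composing with $w$ gives a Hamiltonian diffeomorphism that maps $T(x)$ to $T(y)$ and induces $\Phi$.
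\end{proof}

\section{Proofs of the corollaries}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:BK}]
We are in case (1) of Proposition~\ref{prop:list}, with $h=\alpha-x_2$ and $u(x)=1+x_2-x_1$. Let $e_1,e_2$ be the inward normals of the right and the top edge, so that $\partial D_x=e_2$ and $\partial V_x=e_1-e_2$. Write $A$ as $a$ times the smaller sphere plus $b$ times the larger one. Then
\[
c_1(A)=2(a+b),\qquad(\omega-hc_1)(A)=2(a+b)x_2+2b .
\]
The pair $(\sigma,A)$ acts by $e_2\mapsto e_2$ and $e_1\mapsto\sigma e_1+2k_2e_2$, where $2k_2=1-\sigma-2(a+b)$. The area condition becomes $(1-\sigma)x_1=(1-\sigma-2b)+2k_2x_2$. Now apply Theorem~\ref{thm:main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:probes}]
Both points are midpoints of edges of the square $\Delta_{4/5}=[-\frac15,\frac15]^2$. So their fibres are equivalent by Theorem~\ref{thm:main}.

Consider a symmetric probe through $x=(\pm\frac15,0)$ with primitive direction $v$. By integral transversality, the distance from $x$ to either end is one of the numbers $\ell_i(x)\geqslant\frac45$. The probe fits into $[-1,1]^2$, so $|v_1|,|v_2|\leqslant1$. A diagonal line through $x$ meets one of the two slanted edges, whose normal pairs with $v$ to $\pm2$. So the probe is horizontal or vertical, and it sends $x$ to $\pm x$. Hence $(0,\frac15)$ is never reached.

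For $n>2$, take the polytope $\Delta\times[-\frac12,\frac12]^{n-2}$ and the points $(\frac15,0,0,\dots,0)$ and $(0,\frac15,0,\dots,0)$. Their fibres are equivalent. Consider a probe through $(\pm\frac15,0,0,\dots,0)$ that is not parallel to $\Delta$. It extends by at most $\frac12$ on each side, and all facets are at distance at least $\frac12$. So the point is its midpoint and does not move. Probes parallel to $\Delta$ were treated above.
\end{proof}

\section{Open questions and discussion}\label{sec:q}

Theorems~\ref{thm:main} and~\ref{thm:main2} settle dimension four. In higher dimensions we have shown only that symmetric probes do not suffice, and we do not obtain a classification. Section~\ref{sec:obs} depends on automatic transversality, and Section~\ref{sec:con} depends on the reduced spaces being surfaces. A first test case is the following.

\begin{question}
Are conditions (A1)--(A3) sufficient for toric fibres in $\CP^3$?
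\end{question}

In dimension four, Theorem~\ref{thm:main} shows that a non-vertex fibre on a level $h<M$ is equivalent to infinitely many pairwise disjoint toric fibres exactly when $G_h$ is not cyclic. It says nothing about copies that are not toric fibres.

\begin{question}
Let $X$ be the blow-up of $\CP^2$ of size $\eps<\frac13$, and let $\eps\leqslant d(x)<\frac13$. Is there a finite bound on the number of pairwise disjoint Hamiltonian images of $T(x)$?
\end{question}

\end{document}
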